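\documentclass[a4paper,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}

\makeatletter
\renewcommand{\paragraph}{\@startsection{paragraph}{4}{0pt}{\bigskipamount}{-0.5em}{\normalfont\bfseries}}
\makeatother

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\E}{\mathcal E}
\newcommand{\W}{\mathcal W}
\newcommand{\CR}{\mathcal{CR}}
\newcommand{\db}{\bar\partial}
\newcommand{\Int}{\operatorname{Int}}

\begin{document}
\title[Concave fillings of a generic CR 3-manifold]{On the concave holomorphic fillings\\ of a generic CR 3-manifold}
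\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We attach holomorphic handles along transverse links in order to close up the convex end of the collar of an abstract CR $3$-manifold. We obtain two results:
(1) on every closed $3$-manifold, and for every contact structure on it, an open dense set of strongly pseudoconvex CR structures bound compact strongly pseudoconcave surfaces;
(2) in a simply connected projective manifold without holomorphic $2$-forms, every holomorphic annulus is a limit of collars of compact bordered holomorphic curves.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed connected oriented $3$-manifold, and let $L\subset TM\otimes\C$ be a \textsl{strongly pseudoconvex CR structure}. This means that $L$ is a complex line bundle, the bundle of $(0,1)$-vectors, and that $\xi=TM\cap(L+\bar L)$ is a positive contact structure. A basic problem of CR geometry is to decide whether $(M,L)$ bounds a compact complex surface on its pseudoconvex side. This is equivalent to embeddability in some $\C^N$ (see \cite{HL75}), and it usually fails. The first example goes back to Rossi \cite{Ro65}, and arbitrarily small perturbations destroy even local embeddability \cite{JT82}.

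One can also ask whether $(M,L)$ bounds on its \textsl{pseudoconcave} side, with the CR structure itself prescribed. We will prove that for a generic $L$ it does.

\begin{definition}
A \textsl{concave filling} of $(M,L)$ is a compact connected $4$-manifold $X$, with an integrable almost complex structure smooth up to the boundary, such that $\partial X$ is strongly pseudoconcave and CR isomorphic to $(M,L)$.
\end{definition}

We do not require $X$ to lie in a larger complex surface. That would make $L$ locally embeddable, so it cannot hold on an open set of structures.

Here is what is known. A collar on the pseudoconcave side always exists, by Catlin \cite{Ca94} and Epstein and Henkin \cite{EH97}. Lempert \cite{Le95} proved that every embeddable structure has a concave filling. By a theorem of Kiremidjian \cite{Ki79}, a concave filling with $H^2_c(\Int X,\Theta)=0$ survives small deformations of its boundary. This is a main tool in the stability theory of Lempert \cite{Le94} and of Epstein and Henkin \cite{EH00}. De Oliveira \cite{DO} obtained non-embeddable boundaries by plumbing. Finally, Kasuya and Zuddas \cite{KZ} showed that every contact structure underlies \textsl{some} CR structure with a concave filling. Their CR structure is an output of the construction and cannot be chosen. To our knowledge, there was no contact $3$-manifold for which the structures with a concave filling were known to be dense.

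Let $\CR(M)$ be the space of strongly pseudoconvex CR structures on $M$, with the $C^\infty$ topology. Let $\CR(M,\xi)$ be the subspace of those with contact structure $\xi$. We write $\Delta_r=\{|c|<r\}\subset\C$. Our main results are the following.

\begin{theorem}\label{main}
The CR structures that admit a concave filling contain an open dense subset of $\CR(M)$. The same is true in $\CR(M,\xi)$, for every contact structure $\xi$.
\end{theorem}

\begin{theorem}\label{annuli}
Let $Y$ be a simply connected projective manifold with $H^0(Y,\Omega^2)=0$, and let $\sigma$ be a holomorphic map to $Y$ from a neighborhood of $A=\{r_1\le|c|\le r_2\}$, where $0<r_1<r_2$. Then there are closed connected Riemann surfaces $B_j\supset\Delta_{r_2}$ and holomorphic maps $\sigma_j\colon B_j-\bar\Delta_{r_1}\to Y$ which converge to $\sigma$ uniformly on $\Int A$.
\end{theorem}

Theorem \ref{main} applies in particular to overtwisted contact structures, for which no $L$ bounds on the pseudoconvex side. We stress that it concerns generic structures. We do not decide whether the remaining nowhere dense set contains a structure with no concave filling.

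Our starting point is the handle of Kasuya and Zuddas \cite{KZ}. Its core is a holomorphic curve, and its attaching circle is a transverse knot. It is glued by complexifying a real analytic map, and no plurisubharmonic function has to be extended over it. They attach it to a concave boundary, which changes the contact structure by a surgery. We attach it to the \textsl{convex} end of a collar of $M$, which leaves $M$ untouched.

The proof has three steps. First, we perturb $L$ so that the collar carries a holomorphic function with an open book structure, and we attach handles along the binding. The pages become closed curves, parametrized by an annulus. Next, we extend this family over a compact bordered Riemann surface by means of Theorem \ref{annuli}. Last, we reglue a tube inside the filling, so that Kiremidjian's theorem applies.

The first two steps form a holomorphic counterpart of Eliashberg's symplectic capping \cite{El04}. The open book function comes from Donaldson's peak sections \cite{Do96}, as in \cite{IMP00} and in the work of Giroux and Pardon \cite{GP17} on Stein domains. The proof of Theorem \ref{annuli} adapts the method of normal functions of Poincar\'e and Lefschetz. For conditions under which a given loop bounds exactly, see \cite{HL05}. The last step is in the spirit of the neighborhoods without functions of Falla Luza and Loray \cite{FL22}.

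Section \ref{prelim} collects the results that we quote. In Section \ref{handles} we construct the function and attach the handles. Section \ref{curves} contains the proof of Theorem \ref{annuli}, and Section \ref{fillings} that of Theorem \ref{main}.

\section{Preliminaries}\label{prelim}

\paragraph{Pseudoconcave domains}
A \textsl{concave domain} is a compact connected domain $X$ in a complex surface, with smooth non-empty strongly pseudoconcave boundary. Near the boundary $X=\{\rho\ge0\}$, with $\rho$ strictly plurisubharmonic. We denote the holomorphic tangent bundle by $\Theta$, and we put $\E=\Omega^1\otimes\Omega^2$. The next lemma is classical.

\begin{lemma}\label{max}
Let $E$ be a Hermitian holomorphic vector bundle near a concave domain $X$. There are a compact set $Q\subset\Int X$ and a constant $C$ such that $\sup_X|s|\le C\sup_Q|s|$ for all holomorphic sections $s$ near $X$. For $E=\E$, the same $Q$ and $C$ work for all $C^\infty$-nearby complex structures. Moreover, every holomorphic vector bundle on $\Int X$ has a finite-dimensional space of sections.
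\end{lemma}

\begin{proof}
Fix a thin collar of $\partial X$. For a large constant $b$, the function $\log|s|^2+b\rho$ is strictly plurisubharmonic on the collar wherever $s\ne0$. Each point of $\partial X$ is the center of a holomorphic disk contained in $X$. So this function takes its maximum on the inner boundary of the collar. The collar and $b$ can be kept for nearby structures. The last claim follows from Montel's theorem on a slightly smaller concave domain.
\end{proof}

\begin{theorem}[Andreotti--Vesentini \cite{AV65}, see also \cite{HeL88}]\label{AV}
For a holomorphic vector bundle $E$ near a concave domain $X$, the operator $\db\colon C^\infty(\Int X,E)\to C^\infty_{0,1}(\Int X,E)$ has closed range.
\end{theorem}

Hence Serre duality identifies $H^2_c(\Int X,\Theta)$ with the dual of $H^0(\Int X,\E)$.

\begin{theorem}[Kiremidjian \cite{Ki79}, see also \cite{EH97,EH00}]\label{Ki}
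Let $X$ be a concave domain with $H^2_c(\Int X,\Theta)=0$. Then every CR structure on $\partial X$ sufficiently $C^\infty$-close to the given one is induced by an integrable almost complex structure on $X$, smooth up to the boundary.
\end{theorem}

\paragraph{Stein neighborhoods}
We use the following form of the theorems of Siu and Docquier--Grauert; see \cite[Chapter 3]{Fo17}.

\begin{theorem}\label{retract}
Let $Z$ be a locally closed Stein submanifold of a complex manifold $N$, and let $q\colon N\to D$ be a holomorphic map whose restriction to $Z$ is a submersion. Then a neighborhood of $Z$ has a holomorphic retraction onto $Z$ that preserves $q$.
\end{theorem}

Take $D$ to be a point, and $Z$ to be a non-compact component of a fiber of a submersion $f$ from a surface to a disk. We see that every relatively compact open subset $R\subset Z$ has a neighborhood $R\times\Delta_r$ on which $f$ is the projection, up to a translation.

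\paragraph{Tricanonical curves}
Let $\mathcal H_g$ be the locus of smooth tricanonical curves of genus $g$ in the Hilbert scheme of $\PP^{5g-6}$. The larger locus of stable tricanonical curves is smooth and irreducible \cite{DM69}. By resolving its closure, we obtain a projective manifold $Y_g$ that contains this locus as a Zariski open set. It carries a flat family of projective curves.

\begin{lemma}\label{moduli}
For $g\ge5$, the manifold $Y_g$ is simply connected and $H^0(Y_g,\Omega^2)=0$.
\end{lemma}

\begin{proof}
Up to homotopy, $\mathcal H_g$ is a principal $PGL_{5g-5}(\C)$-bundle over the classifying space of the mapping class group. So $\pi_1(\mathcal H_g)$ is generated by a loop in a fiber and by lifts of Dehn twists. The first loop lies on an orbit of $\C^*$, whose closure in $Y_g$ is a rational curve. The lifts can be chosen as meridians of the divisor of nodal curves. All these loops are trivial in $Y_g$, and $\pi_1(\mathcal H_g)\to\pi_1(Y_g)$ is onto.

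The fiber has no rational cohomology in degrees $1$ and $2$. By Harer's theorem \cite{Ha83}, $H^2(\mathcal H_g,\Q)$ is therefore spanned by the first Chern class of the Hodge bundle. The kernel of $H^2(Y_g,\Q)\to H^2(\mathcal H_g,\Q)$ is spanned by divisors. Thus all of $H^2(Y_g,\Q)$ has type $(1,1)$.
\end{proof}

\section{Holomorphic handle attaching}\label{handles}

This section is devoted to the following statement.

\begin{theorem}\label{fibered}
Every real analytic $L\in\CR(M)$ is a limit of structures $L'$ with the following property. There are a complex surface $Z$, a holomorphic submersion $f\colon Z\to\Delta_1$, a closed domain $W\subset Z$ with strongly pseudoconcave boundary $(M,L')$, and radii $0<4c_0<c_1<1/4$, such that:
\begin{enumerate}
\item $f|_W$ is proper, and $|f|<1/4$ on $Z-\Int W$;
\item $f$ is proper over $\{c_0<|c|<1\}$, and each component of the preimage of this annulus has connected fibers of genus at least $5$;
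\item each such component has a holomorphic section near the circle $|c|=c_1$ that is disjoint from $W$;
\item $f^{-1}(0)$ has a non-compact component that meets $\Int W$.
\end{enumerate}
\end{theorem}

Since $L$ is real analytic, $M$ is a real analytic hypersurface $\{\rho=0\}$ in a complex surface $(U,J)$, with $\rho$ strictly plurisubharmonic and $d\rho\neq0$. We fix a Hermitian metric on $U$, with distance $d$. We write $\xi$ for the complex tangencies of all the level sets of $\rho$.

Our objects will depend on a large integer $k$, and constants will not. An object is \textsl{negligible} if each of its $C^m$ norms is $O(e^{-bk})$ for some $b>0$. It is \textsl{moderate} if each of these norms is $e^{o(k)}$. The product of a negligible object and a moderate one is negligible.

\begin{lemma}\label{peak}
There are $\eta,C>0$ and, for large $k$, a function $h$ on $\{|\rho|\le k^{-2/3}\}$ such that $h$ is moderate, $\db h$ is negligible, and
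\[
|h|\le Ce^{k\rho},\qquad |\partial h-2kh\,\partial\rho|\le Ck^{1/2}e^{k\rho},\qquad |h|+k^{-1/2}\bigl|\partial h|_\xi\bigr|\ge4\eta e^{k\rho}.
\]
\end{lemma}

\begin{proof}
For $p\in M$, let $\psi_p$ be the Levi polynomial of $\rho$ at $p$. It is holomorphic on a ball of fixed radius around $p$. There, for some $b>0$,
\[
\psi_p(p)=0,\qquad \operatorname{Re}\psi_p\le\rho-2b\,d(p,\cdot)^2,\qquad |\partial\psi_p-2\partial\rho|\le C\,d(p,\cdot).
\]
Let $z_p$ be a holomorphic coordinate vanishing at $p$, with $dz_p$ of unit norm on $\xi_p$. Let $\chi_p$ be a cut-off function on the ball, equal to $1$ on the ball of half the radius. All choices are made with bounds uniform in $p$. Put
\[
\phi_{p,0}=\chi_pe^{k\psi_p},\qquad \phi_{p,1}=k^{1/2}z_p\,\phi_{p,0}.
\]
Give the trivial line bundle the norm $e^{-k\rho}|\cdot|$, with Chern connection $\nabla=d-2k\partial\rho$. In this norm
\[
|\nabla^m\phi_{p,i}|\le Ck^{m/2}e^{-bk\,d(p,\cdot)^2}\qquad(m\le2).
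\]
Consider the jet $j(\phi)=(\phi,k^{-1/2}\partial\phi|_\xi)$. It is a section of a Hermitian bundle of rank two, and $\partial\phi|_\xi=\nabla^{1,0}\phi|_\xi$. The jets of $\phi_{p,0}$ and $\phi_{p,1}$ are orthonormal at $p$. So their wedge product has norm at least $1/2$ within distance $\epsilon k^{-1/2}$ of $p$, for a fixed $\epsilon>0$.

Let $P$ be a maximal $\epsilon k^{-1/2}$-separated subset of $M$. Put $h=\sum_{p\in P,\,i}a_{p,i}\phi_{p,i}$, with $|a_{p,i}|\le1$. Summing the Gaussian bounds gives the first two inequalities. It also shows that $|j(h)|$ is $C_1k^{1/2}$-Lipschitz, for a constant $C_1$. The function $h$ is moderate. The form $\db h$ is negligible, since it comes from the cut-off functions.

Now choose the $a_{p,i}$ independently and uniformly in the unit disk. For a small $\theta>0$, let $P'$ be a maximal $\theta k^{-1/2}$-separated subset of $M$. For $x\in P'$, let $h_x$ be the partial sum over the points $p$ with $d(x,p)\le|\log\theta|\,k^{-1/2}$. Then $|j(h-h_x)(x)|\le\theta$ if $\theta$ is small.

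Consider the event $|j(h_x)(x)|\le(2C_1+2)\theta$. Its probability is at most $C\theta^4$, as one sees by fixing all coefficients except the two at a nearest point of $P$. It is independent of the collection of all the other such events, except for at most $C(|\log\theta|/\theta)^3$ of them. The product of these two bounds tends to $0$ with $\theta$. By the Lov\'asz local lemma \cite[Chapter 5]{AS}, for a small $\theta$ independent of $k$, some choice of coefficients avoids all the events.

For this choice, $|j(h)|\ge\theta$ within distance $2\theta k^{-1/2}$ of $P'$. This region contains $\{|\rho|\le k^{-2/3}\}$ for large $k$. We take $\eta=\theta/4$.
\end{proof}

The last two inequalities of the lemma imply, for large $k$,
\begin{equation}\label{lower}
\bigl|\partial h|_\xi\bigr|\ge2\eta k^{1/2}e^{k\rho}\ \text{ where } |h|\le2\eta e^{k\rho},\qquad |\partial h|\ge e^{k\rho}\ \text{ everywhere.}
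\end{equation}
From now on
\[
\tau=k^{-3/4},\qquad \delta=e^{-k\tau/4},\qquad U_k=\{|\rho|<2\tau\}.
\]
Note that $\delta$ is smaller than any fixed power of $1/k$.

\begin{proposition}\label{exact}
For large $k$, there are a complex structure $J_k$ on $U_k$ and a $J_k$-holomorphic function $f$ such that:
\begin{enumerate}
\item $J_k-J$ is negligible;
\item $|f|\le Ce^{k\rho}$ and $df\neq0$, and $df|_\xi\colon\xi\to\C$ is bijective wherever $|f|\le\eta e^{k\rho}$;
\item $K=M\cap f^{-1}(0)$ is a real analytic transverse link;
\item for a thin complexification $K_\C$ of $K$, there is a $J_k$-holomorphic embedding
\[\Phi\colon K_\C\times\Delta_\delta\to\{|\rho|<\tau/8\}\]
with $f(\Phi(x,c))=c$, and with $\Phi(x,0)=x$ for $x\in K$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $M_\C$ be a complexification of $M$. The bundle $L$ extends to a holomorphic line subbundle of $TM_\C$, which has a holomorphic complement $N$ near $M$. The inclusion $M\subset U$ extends to a holomorphic submersion $\pi\colon M_\C\to U$ with $\ker d\pi=L$. Near $M$, we fix a smooth section $\iota$ of $\pi$ that is the identity on $M$.

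The squared distance from $M$ is strictly plurisubharmonic near $M$ in $M_\C$. So the tubes $G_r$ of small radius $r$ are Stein. For forms with values in a fixed holomorphic bundle, H\"ormander's $L^2$ estimate holds on $G_r$ with a constant independent of $r$; see \cite[Chapter VIII]{De}. We take $r$ to be a large constant multiple of $\tau$, and we allow ourselves to halve it finitely many times. By interior estimates, a negligible (resp. moderate) $\db$-closed $(0,1)$-form then has a negligible (resp. moderate) primitive.

In particular, there is a holomorphic function $F$ on $G_r$ with $F-h\circ\pi$ negligible. The holomorphic form $\lambda=dF|_L$ is negligible. By \eqref{lower}, the holomorphic form $\vartheta=dF|_N$ has no zeros, and $1/|\vartheta|$ is moderate. Hence $N$ has a moderate smooth section $V_0$ with $\vartheta(V_0)=1$.

Contraction with $\vartheta$ maps $\Lambda^2N$ isomorphically onto $\ker\vartheta$. So $\db V_0=\vartheta\lrcorner\,\beta$, for a moderate $\db$-closed form $\beta$ with values in $\Lambda^2N$. Solve $\db w=\beta$ with $w$ moderate. Then $V=V_0-\vartheta\lrcorner\, w$ is a moderate holomorphic vector field, and $dF(V)=1$. The holomorphic line field
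\[
\widetilde L=\{v-\lambda(v)V\mid v\in L\}
\]
differs negligibly from $L$, and $dF$ vanishes on it.

A holomorphic line field is a holomorphic foliation, and $\iota$ is transverse to $\widetilde L$. We define $J_k$ by pulling back the transverse complex structure through $\iota$, and we put $f=F\circ\iota$. The same construction applied to $L$ gives $J$. So $J_k-J$ and $f-h$ are negligible. Now (1), (2) and (3) follow from Lemma \ref{peak} and \eqref{lower}, since $f=F$ on $M$. Projection along the leaves of $\widetilde L$ defines a holomorphic map $\widetilde\pi\colon G_{1/k}\to(U_k,J_k)$. It differs negligibly from $\pi$, and $f\circ\widetilde\pi=F$.

To prove (4), note that $F$ is bounded on $G_{2/k}$. So its derivatives on $G_{1/k}$ are bounded by powers of $k$. Along $K$, the inverse of $dF|_\xi$ is bounded, by \eqref{lower}. Hence, for some fixed $n$, the link $K$ has curvature at most $k^n$ and a tubular neighborhood of radius $k^{-n}$.

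For $x\in K$, let $v_x\in\bar L_x$ be the vector with $dF(v_x)=1$. Let $\exp$ be the complexified exponential map of a real analytic metric on $M$. By the implicit function theorem, the equation
\[
F(\exp_x(\zeta v_x))=c
\]
has a solution $\zeta(x,c)$ for $|c|\le2\delta$, with $\zeta(x,0)=0$. It is real analytic, and holomorphic in $c$. After increasing $n$, both $\zeta$ and its derivative along $K$ are $O(k^n\delta)$.

Put $\Phi(x,c)=\widetilde\pi(\exp_x(\zeta(x,c)v_x))$. Then $f\circ\Phi=c$, and $\Phi(\cdot,c)$ is $O(k^n\delta)$-close to the inclusion of $K$ in the $C^1$ norm. So $\Phi(\cdot,c)$ is an embedding, and $\Phi$ embeds $K\times\bar\Delta_\delta$. Its holomorphic extension in $x$ has invertible differential along this set. It is therefore an embedding if $K_\C$ is thin enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fibered}]
We give $U_k$ the structure $J_k$, for which $\rho$ is still strictly plurisubharmonic. By Proposition \ref{exact}(2), for $-\tau\le t\le0$ the map
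\begin{equation}\label{product}
(f,\rho)\colon\{|f|<\eta e^{kt},\ t\le\rho\le\tau\}\longrightarrow\Delta_{\eta e^{kt}}\times[t,\tau]
\end{equation}
is a proper submersion. So it is a trivial bundle with fiber $K$.

Take $t=-\tau/8$. For $|c|<\delta$, the set $\{f=c,\ -\tau/8\le\rho\le\tau\}$ is a union of annuli. The components of $\Phi(K\times\{c\})$ are core circles of these annuli, by continuity in $c$. Thus $\Phi(K\times\Delta_\delta)$ cuts $\{|f|<\delta,\ -\tau<\rho\le\tau\}$ into two parts. Let $Z_0$ be the closed part that contains the points with $\rho\le-\tau/8$.

Let $\Sigma$ be a closed Riemann surface of genus $5$ with an open coordinate disk removed. Our handle is $\Sigma\times\Delta_\delta$. For each component $K_i$ of $K$, choose a real analytic diffeomorphism $\partial\Sigma\to K_i$ and complexify it. We choose its orientation so that $\Sigma$ falls on the side opposite to $Z_0$. Composing with $\Phi$, we attach a copy of the handle holomorphically to $Z_0$. The result of all these attachments is a complex surface $Z$. The projections of the handles extend $f$ to a submersion $Z\to\Delta_\delta$.

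Let $W$ be the complement in $Z$ of the points of $Z_0$ with $\rho<-\tau/2$. Put
\[
c_0=2Ce^{-k\tau},\qquad c_1=e^{-7k\tau/8}.
\]
We verify the statement with all radii multiplied by $\delta$; it then suffices to replace $f$ by $f/\delta$.

On $\{\rho\le-\tau/2\}$ we have $|f|\le Ce^{-k\tau/2}<\delta/4$. This gives (1). It also shows that $\partial W$ is the whole level set $\{\rho=-\tau/2\}$, which is a strongly pseudoconcave boundary. Identify this level set with $M$ by the gradient flow of $\rho$. Its CR structure tends to $L$ as $k\to\infty$, by Proposition \ref{exact}(1).

We have $|f|<c_0$ near $\{\rho=-\tau\}$, so $f$ is proper over $\{c_0<|c|<\delta\}$. There are no compact curves in $U_k$. So each component of a fiber over this annulus contains a copy of $\Sigma$, and has genus at least $5$. The components of the fibers form a covering of the annulus. It is trivial, because the handles provide a section through each of its points. This proves (2).

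For large $k$ we have $4c_0<c_1<\eta e^{-3k\tau/4}$. Apply \eqref{product} with $t=-3\tau/4$. Each component in (2) contains a torus in $\{|f|=c_1,\ \rho=-3\tau/4\}$, which is a trivial circle bundle over $|c|=c_1$. Take a smooth section of this bundle. Approximate it by a real analytic section of $f$ over the circle, and complexify. This gives (3).

Finally, $K\ne\emptyset$. Otherwise $|f|\ge\eta$ on $M$ by \eqref{product}, so $|f|$ takes the value $\delta/2$ on $Z=Z_0$, and we get a compact curve in $U_k$. By \eqref{product} with $t=-\tau$, each component of $f^{-1}(0)$ consists of a copy of $\Sigma$ and a half-open annulus. This proves (4).
\end{proof}

\section{Boundaries of holomorphic curves}\label{curves}

Here we prove Theorem \ref{annuli}. Multiplying $Y$ by $\PP^2$, we may assume that $n=\dim Y\ge2$. We first reduce the problem to a surface.

\begin{lemma}\label{surface}
There are a smooth surface $S\subset\PP^1\times Y$ and a section $a$ of the projection $p\colon S\to\PP^1$, defined near $A$ and arbitrarily close to the graph of $\sigma$, such that:
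\begin{enumerate}
\item $S$ is simply connected, and $p$ has connected fibers;
\item the image $\Lambda$ of $H^2(S,\Z)$ in $H^2(S,\OO)$ is dense.
\end{enumerate}
\end{lemma}

\begin{proof}
Embed $Y$ in a projective space. Holomorphic vector bundles on an annulus are trivial. So there are linear forms $\ell_1(c),\dots,\ell_n(c)$, holomorphic in $c$, that vanish at $\sigma(c)$ and have independent differentials on $T_{\sigma(c)}Y$.

Approximate $\ell_1,\dots,\ell_{n-1}$ by Laurent polynomials in $c$. Multiplied by a power of $c$, they become sections of a very ample bundle $\OO(e)\boxtimes\OO(1)$. After a further small perturbation, the first $n-2$ of them cut out a smooth threefold $T$, and the last one cuts out a smooth surface $S\subset T$. The perturbed forms and $\ell_n$ have a common zero near $\sigma(c)$, by the implicit function theorem. This defines $a$. The Lefschetz theorems give (1), and also $H^{2,0}(T)=0$.

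We show that (2) holds if $S$ is very general in its linear system on $T$; see \cite{Vo} for the Lefschetz theory used here. Let $\mathcal N\subset H^2(S,\Q)$ be the space of classes whose $(1,1)$-component is zero. For a fixed class, this condition is real analytic on the universal cover of the space of smooth members. By Baire's theorem, for very general $S$ it holds at $S$ only if it holds everywhere. So $\mathcal N$ is invariant under monodromy.

The intersection form is positive definite on $\mathcal N$, whereas vanishing cycles have square $-2$. By the Picard--Lefschetz formula, $\mathcal N$ is then orthogonal to all vanishing cycles. So its elements come from $T$ and have type $(1,1)$. Thus $\mathcal N=0$.

If $\Lambda$ were not dense, some non-zero real linear form on $H^2(S,\OO)=H^2(S,\R)/H^{1,1}_\R$ would be integral on $\Lambda$. By Poincar\'e duality, it would give a non-zero element of $\mathcal N$.
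\end{proof}

Put $D^+=\{|c|\le r_2\}$ and $D^-=\{|c|\ge r_1\}\cup\{\infty\}$. Let $S^\pm=p^{-1}(D^\pm)$, $S^0=p^{-1}(A)$ and $C_c=p^{-1}(c)$. Holomorphic objects on these compact sets are understood to be defined in a neighborhood.

The sheaf $\mathcal R=R^1p_*\OO$ is a vector bundle, say of rank $g$, with fibers $H^1(C_c,\OO)$; see \cite[III.11]{BHPV}. An element $\nu\in\mathcal R_c$ defines a line bundle $P_\nu=\exp\nu$ on $C_c$. Exponentiating \v Cech cocycles for a frame of $\mathcal R$ shows that the $P_\nu$ form holomorphic families over $D^+$ and over $D^-$. These families are isomorphic over $A$.

Choose a holomorphic coordinate $w$ on the fibers near $a(A)$, vanishing on $a(A)$. Let $a(c,w)$ be the corresponding point of $C_c$. By the exponential sequence, there are a holomorphic map $\alpha(c,w)\in\mathcal R_c$ with $\alpha(c,0)=0$, and isomorphisms
\begin{equation}\label{AJ}
\OO(a(c,w))\cong\OO(a(c))\otimes P_{\alpha(c,w)}
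\end{equation}
that depend holomorphically on $(c,w)$. Put $\alpha'=\partial_w\alpha(\cdot,0)$. A section of $\mathcal R$ over $A$ is a \v Cech cocycle for the cover $\{D^+,D^-\}$. So it has a class in $H^1(\PP^1,\mathcal R)=H^2(S,\OO)$.

\begin{lemma}\label{split}
After an arbitrarily small perturbation of $a$, the following hold:
\begin{enumerate}
\item the classes of $\alpha'w$, for Laurent polynomials $w(c)$, exhaust $H^2(S,\OO)$;
\item there are line bundles $L^\pm$ on $S^\pm$ with $L^-\cong L^+\otimes\OO(a)$ on $S^0$.
\end{enumerate}
\end{lemma}

\begin{proof}
On a smooth fiber, $\alpha'(c)$ is the derivative of the Abel--Jacobi map. So the Serre pairing of $\alpha'w$ with a holomorphic $2$-form $\omega$ on $S$ is a non-zero constant multiple of
\[
\oint w(c)\,\omega_{a(c)}(\partial_w,\partial_c)\,dc.
\]
Hence (1) holds unless some $\omega\ne0$ vanishes at every point of $a(A)$. We exclude this by moving $a$ through finitely many general points. Condition (1) then persists under small perturbations.

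By the Mayer--Vietoris sequence, the obstruction to (2) lies in $H^2(S,\OO^*)$. This group equals $H^2(S,\OO)/\Lambda$, because $H^3(S,\Z)=0$. Replacing $a(c)$ by $a(c,w(c))$ adds to the obstruction the class of $\alpha(c,w(c))$. By (1), these classes cover a neighborhood of $0$ as $w$ ranges over any neighborhood of $0$. Since $\Lambda$ is dense, an arbitrarily small $w$ kills the obstruction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{annuli}]
We take $a$ as in Lemma \ref{split}, with the coordinate $w$ centered along it. Twist both $L^\pm$ by a high power of an ample bundle on $S$. Then $H^1(C_c,L^\pm)=0$ for $c\in D^\pm$, and $L^+$ is generated by its sections.

We trivialize $\mathcal R$ over $D^+$ and, separately, over $D^-$. For small $\nu$, the spaces $H^0(C_c,L^\pm\otimes P_\nu)$ form vector bundles over the product of $D^\pm$ with a ball. We trivialize these too. Their ranks are $m$ for $L^+$ and $m+1$ for $L^-$.

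There is a section $s_0^+$ of $L^+$ on $S^+$ with no zeros on $a(A)$. Indeed, such a section exists on $S^0$; we approximate its components by Laurent polynomials and multiply by a power of $c$.

Let $1_{a(c,w)}$ be the canonical section of $\OO(a(c,w))$. Using \eqref{AJ} and Lemma \ref{split}(2), define for $c\in A$
\[
\mu_c(\nu,s,w)=\bigl(\nu+\alpha(c,w),\ s\cdot1_{a(c,w)}\bigr).
\]
Here $s\in H^0(C_c,L^+\otimes P_\nu)$, and the product lies in $H^0(C_c,L^-\otimes P_{\nu+\alpha(c,w)})$. We read the source in the trivializations over $D^+$, and the target in those over $D^-$. Both have dimension $q=g+m+1$. Write $\mu_c(0,s_0^+(c),0)=(0,s_0^-(c))$, and let $E(c)$ be the derivative of $\mu_c$ at this point.

The matrix $E(c)$ is invertible. Indeed, along a vector $(\dot\nu,\dot s,\dot w)$ in its kernel, the zero divisor of $s\cdot1_{a(c,w)}$ is constant to first order. Near $a(c)$ this divisor is the simple point $a(c,w)$. So $\dot w=0$, and then $\dot\nu=0$ and $\dot s=0$.

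Let $\W$ be the Banach algebra of Laurent series $\sum u_lc^l$ with norm $\sum|u_l|\max(r_1^l,r_2^l)$. Let $\W_{\ge d}$ and $\W_{\le d}$ be the subspaces with exponents $l\ge d$ and $l\le d$. For $d\ge0$, consider
\[
\Psi_d(\nu^+,u^+,w,\nu^-,u^-)=\mu(\nu^+,s_0^++u^+,w)-(\nu^-,s_0^-+u^-)\in\W^q,
\]
where
\[
(\nu^+,u^+)\in\W_{\ge0}^{\,g+m},\qquad w\in\W,\qquad \nu^-\in\W_{\le0}^{\,g},\qquad u^-\in\W_{\le d}^{\,m+1}.
\]
This map is holomorphic near $0$, and $\Psi_d(0)=0$. Let $I_d$ be the range of its derivative at $0$. We claim that $I_d=\W^q$ for large $d$.

First, $I_0$ has finite codimension. Choose a Laurent polynomial matrix $E_1$, with exponents at least $-e$, such that $EE_1-1$ has operator norm at most $1/2$ on $\W^q$. Write any $u\in\W^q$ as $u'+u''$, with $u'\in\W^q_{\ge e}$ and $u''\in\W^q_{\le e-1}$. Then
\[
E_1u'\in\W^q_{\ge0},\qquad \|E(E_1u')+u''-u\|\le\|u\|/2.
\]
By iteration, $\W^q=E\,\W^q_{\ge0}+\W^q_{\le e-1}$. Since $I_0\supset E\,\W^q_{\ge0}+\W^q_{\le0}$, the assertion follows. In particular each $I_d$ is closed, being the range of a bounded operator and of finite codimension.

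Second, the union of the $I_d$ is dense. Its closure contains $0\oplus\W^{m+1}$. The first components of the elements of $I_d$ are the sections $\nu^++\alpha'w-\nu^-$ of $\mathcal R$. The quotient of $\W^g$ by the sections $\nu^+-\nu^-$ is $H^1(\PP^1,\mathcal R)$, as one sees by splitting $\mathcal R$ into line bundles. So the first components exhaust $\W^g$, by Lemma \ref{split}(1).

An increasing sequence of closed subspaces of finite codimension is eventually constant. This proves the claim.

Fix such a $d$. By the surjective mapping theorem, $\Psi_d$ maps each neighborhood of $0$ onto a neighborhood of $0$. Choose a vector $s_1$ of Laurent polynomials very close to $s_0^-$, and take a small solution of $\Psi_d=(0,s_1-s_0^-)$. With $s^+=s_0^++u^+$ and $s^-=s_1+u^-$, we obtain
\begin{equation}\label{match}
\mu(\nu^+,s^+,w)=(\nu^-,s^-).
\end{equation}
Here $s^+$ is a holomorphic section of $L^+\otimes P_{\nu^+}$ over $\Int D^+$. Likewise, $s^-$ is a section of $L^-\otimes P_{\nu^-}$ over $\Int D^-$, holomorphic except for a pole along $C_\infty$. The section $\widetilde a(c)=a(c,w(c))$ is arbitrarily close to $a$, and $s^+$ has no zeros on it.

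Let $Z^\pm$ be the normalization of the union of the non-vertical components of the zero set of $s^\pm$. It is a finite branched covering of $\Int D^\pm$. By \eqref{match}, over $\Int A$ the covering $Z^-$ is the disjoint union of $Z^+$ and of the sheet $\widetilde a$. So we can glue $Z^-$ to $Z^+\sqcup\Delta_{r_2}$, identifying the sheet $\widetilde a$ with $\Int A\subset\Delta_{r_2}$. The result is a finite branched covering of $\PP^1$.

Let $B$ be its component containing the added disk. The maps $Z^\pm\to S\to Y$ define a holomorphic map $B-\bar\Delta_{r_1}\to Y$. On $\Int A$ it is the $Y$-component of $\widetilde a$, which is arbitrarily close to $\sigma$.
\end{proof}

\section{Concave fillings}\label{fillings}

We now combine the two previous sections. A \textsl{tube} for a concave domain $X$ is an open subset $R\times\Delta_r$ of the ambient surface, with the following properties: $R$ is a connected open Riemann surface, $R\times\{0\}$ meets $\Int X$, and $X\cap(R\times\Delta_r)\subset R_0\times\Delta_r$ for some compact $R_0\subset R$.

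\begin{proposition}\label{dense}
The boundaries of concave domains with a tube are dense in $\CR(M)$.
\end{proposition}

\begin{proof}
Real analytic structures are dense. So it suffices to approximate a structure $L'$ as in Theorem \ref{fibered}, whose notation we keep.

Let $\mathcal Z$ be a component of $f^{-1}\{c_0<|c|<1\}$, with fibers of genus $g\ge5$. The direct image of the third power of the relative canonical bundle is trivial. A frame of it embeds $\mathcal Z$ in the product of the annulus with $\PP^{5g-6}$. It also defines a holomorphic map $\sigma$ from the annulus to $\mathcal H_g\subset Y_g$.

By Lemma \ref{moduli}, Theorem \ref{annuli} applies to $\sigma$ on $A=\{c_1/2\le|c|\le3/4\}$. Pull back the family over $Y_g$ by $\sigma_j$, keeping only the component of $B_j-\bar\Delta_{c_1/2}$ that contains $\Int A$. For large $j$, we have $\sigma_j(\Int A)\subset\mathcal H_g$. So the singular fibers are finite in number and lie outside $\Int A$. Let $\mathcal Z_j$ be a resolution of the total space. Over $\Int A$, the surfaces $\mathcal Z_j$ converge smoothly to $\mathcal Z$ inside $\Int A\times\PP^{5g-6}$.

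By Theorem \ref{fibered}(3), there are a thin annulus $A_1$ around $|c|=c_1$ and a holomorphic section of $\mathcal Z$ over $A_1$ that misses $W$. Choose a closed neighborhood $W'$ of $W$ on which $f$ is proper and which misses these sections, for all components $\mathcal Z$. Such a section is a relatively ample divisor. So its complement in $\mathcal Z|_{A_1}$ is Stein.

By Theorem \ref{retract}, this complement is a fiber-preserving holomorphic retract of a neighborhood in $A_1\times\PP^{5g-6}$. Restrict the retraction to $\mathcal Z_j$, and invert it near the compact set $\mathcal Z\cap W'\cap\{|f|=c_1\}$. Patch the inverse with that of a smooth fiber-preserving retraction, by a partition of unity. We obtain fiber-preserving diffeomorphisms
\[
\Gamma_j\colon\mathcal Z|_{\{c_1\le|c|\le1/2\}}\longrightarrow\mathcal Z_j|_{\{c_1\le|c|\le1/2\}}
\]
that converge smoothly to the identity. They extend holomorphically to a neighborhood of that compact set.

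Do this for every component $\mathcal Z$. On the open set
\[
\{|f|<c_1\}\cup\bigl(\Int W'\cap\{|f|<1/2\}\bigr)\subset Z,
\]
keep the complex structure where $|f|\le c_1$, and use the pull-back by $\Gamma_j$ where $|f|\ge c_1$. The two structures agree near $|f|=c_1$. So they define a complex structure, which tends to the original one as $j\to\infty$.

By Theorem \ref{fibered}(1), the set $\{1/4<|f|<1/2\}$ lies in $\Int W$. Along it we glue, by means of $\Gamma_j$, the part of each $\mathcal Z_j$ that lies over $B_j-\bar\Delta_{1/4}$. The union of these parts with $W\cap\{|f|<1/2\}$ is compact, and its boundary is $\partial W$. Let $X_j$ be its component containing $\partial W$. For large $j$ it is a concave domain, and the CR structure of its boundary tends to $L'$.

Nothing has changed near $f^{-1}(0)$. Take the component of $f^{-1}(0)$ given by Theorem \ref{fibered}(4). It meets $\partial W$, since it is non-compact and $f|_W$ is proper. Let $R$ be a connected relatively compact neighborhood, in this component, of its intersection with $W$. A thin product neighborhood of $R$, given by Theorem \ref{retract}, is a tube for $X_j$.
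\end{proof}

\begin{proposition}\label{kill}
Let $(X,J)$ be a concave domain with a tube. There are complex structures $J_\epsilon$ near $X$, converging smoothly to $J$ as $\epsilon\to0$, for which $H^0(\Int X,\E)=0$ when $\epsilon>0$ is small.
\end{proposition}

\begin{proof}
Choose slightly smaller concave domains $X'\subset\Int X''$ and $X''\subset\Int X$. We may assume that $R'=(R\times\{0\})\cap\Int X'$ is non-empty. It is a divisor in $\Int X'$. The space $V=H^0(\Int X',\E)$ is finite-dimensional, by Lemma \ref{max}.

Use coordinates $(x,c)$ on the tube near a point of $R'$, and write
\[
s=(a\,dx+b\,dc)\otimes(dx\wedge dc)\qquad(s\in V).
\]
The orders of vanishing along $c=0$ of the non-zero coefficients $a$ and $b$ take finitely many values. Fix an integer $m\geq1$ larger than all of them.

For $u\in\OO(R)$, put $\phi=u(x)c^{-m}$ and $v_u=\phi\,\partial_c$. The Lie derivative of $s$ is
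\[
\mathcal L_{v_u}s=\bigl[(\phi a_c+\phi_ca+\phi_xb)\,dx+(\phi b_c+2\phi_cb)\,dc\bigr]\otimes(dx\wedge dc).
\]
If $b=b_lc^l+\cdots$ with $b_l\ne0$, the second coefficient begins with $(l-2m)ub_lc^{l-m-1}$. If $b=0$ and $a=a_lc^l+\cdots$ with $a_l\neq0$, the first one begins with $(l-m)ua_lc^{l-m-1}$. So, for each $s\ne0$, the linear map sending $u$ to the polar part of $\mathcal L_{v_u}s$ along $R'$ is injective.

Let $V'$ be the space of meromorphic sections of $\E$ on $\Int X'$ with poles only along $R'$, of order at most $m+1$. It is also finite-dimensional. For each $[s]\in\PP(V)$, consider the functions $u$ for which $\mathcal L_{v_u}s$ has the polar part of some element of $V'$. They form a space of dimension at most $\dim V'$. Now restrict $u$ to a subspace of $\OO(R)$ of finite dimension greater than $\dim V+\dim V'$. By counting dimensions in the incidence variety, we find $u$ such that
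\begin{equation}\label{generic}
\text{for no } s\in V-\{0\} \text{ does } \mathcal L_{v_u}s \text{ have the polar part of an element of } V'.
\end{equation}

Let $\chi(c)$ be a cut-off function equal to $1$ for $|c|\le r/2$ and to $0$ for $|c|\ge3r/4$. On the part of the tube near $X$ where $|c|>r/4$, put
\[
\gamma_\epsilon(x,c)=(x,\ c+\epsilon\,\chi(c)\,u(x)c^{-m}).
\]
Define $J_\epsilon=\gamma_\epsilon^*J$ there, and $J_\epsilon=J$ elsewhere. This is a complex structure for small $\epsilon$, since $\gamma_\epsilon$ is holomorphic for $|c|<r/2$ and is the identity for $|c|\ge3r/4$.

Suppose that, for a sequence $\epsilon_n\to0$, there are non-zero $J_{\epsilon_n}$-holomorphic sections $s_n$ of $\E$ on $\Int X$. Normalize them by $\sup_{X''}|s_n|=1$. By elliptic estimates, a subsequence converges smoothly on compact subsets of $\Int X''$ to a $J$-holomorphic section $s$. Lemma \ref{max}, applied to $X''$, shows that $s\ne0$. So $s$ restricts to a non-zero element of $V$.

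Cover $\Int X'$ by two open sets. The set $O_1$ consists of the points of the tube with $|c|<r/2$. The set $O_2$ is the complement of the points of the tube with $|c|\le r/3$. The section $s_n$ is $J$-holomorphic on $O_1$. The section $t_n=(\gamma_{\epsilon_n}^{-1})^*s_n$, extended by $s_n$ outside the tube, is $J$-holomorphic on $O_2$. On $O_1\cap O_2$ we have $s_n=\gamma_{\epsilon_n}^*t_n$. Hence
\[
(s_n-t_n)/\epsilon_n\longrightarrow\mathcal L_{v_u}s
\]
uniformly on compact subsets of $O_1\cap O_2$.

Thus the cocycle $\mathcal L_{v_u}s$ is a limit of coboundaries. By a partition of unity and Theorem \ref{AV}, it is a coboundary. That is, $\mathcal L_{v_u}s=e_2-e_1$, with $e_i$ holomorphic on $O_i$. Then $e_2$ extends over $O_1$ as $e_1+\mathcal L_{v_u}s$. This is an element of $V'$ with the polar part of $\mathcal L_{v_u}s$, contrary to \eqref{generic}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
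Let $\mathcal U\subset\CR(M)$ be the interior of the set of structures that have a concave filling. By Propositions \ref{dense} and \ref{kill}, the boundaries of concave domains $X$ with $H^0(\Int X,\E)=0$ are dense in $\CR(M)$. These domains satisfy $H^2_c(\Int X,\Theta)=0$, by Serre duality. So their boundaries belong to $\mathcal U$, by Theorem \ref{Ki}. Hence $\mathcal U$ is open and dense.

Now let $L\in\CR(M,\xi)$, and take $L_j\in\mathcal U$ converging to $L$. By Gray's stability theorem, there are diffeomorphisms converging to the identity that carry $L_j$ into $\CR(M,\xi)$, for large $j$. The set $\mathcal U$ is invariant under these diffeomorphisms. So $\mathcal U\cap\CR(M,\xi)$ is open and dense in $\CR(M,\xi)$.
\end{proof}

\begin{remark}
Removing a coordinate ball from a concave filling gives a complex cobordism. So every $L\in\mathcal U$ is the concave end of a complex cobordism whose convex end is the standard CR sphere. Here both CR structures are prescribed, whereas \cite{KZ} prescribes the contact structures.
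\end{remark}

\begin{remark}
The genus of the curves $B_j$ is not controlled, and neither is the size of the neighborhoods given by Theorem \ref{Ki}. For this reason the argument does not pass to the limit, and the existence of a concave filling for \textsl{every} CR structure remains open.
\end{remark}

\end{document}
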